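\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ent}{\mathsf H}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\Omegat}{\widetilde\Omega}
\numberwithin{equation}{section}
\title{Nearly Tight Query Bounds for Counting Matroid Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine, up to polylogarithmic factors, the number of oracle queries
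needed to count the bases of a matroid approximately. For rank $r$ on $n$
elements, put $k=\min\{r,n-r\}$. Every randomized algorithm with relative
error $2^{-\Omega(k)}\le\eps\le1/2$ needs $\Omegat(k^2/\eps^2)$ rank queries,
and simulated annealing attains this bound. Since a nearly uniform basis costs
only $\Ot(k)$ queries, counting is quadratically more expensive than sampling.
The lower bound extends to the Tutte polynomial at every fixed $x,y\ge1$ with
$(x-1)(y-1)<1$. The key lemma concerns a sum of $N$ independent terms observed
through adaptive linear queries. If the terms violate an integer relation that
all queries obey, then the posterior variance of the sum remains of order $N$
until the answers have entropy of order $N$. We apply it to a family of local
modifications of the uniform matroid whose rank functions satisfy a linear
relation that their numbers of bases do not.
\end{abstract}

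\section{Introduction}
Counting the bases of a matroid includes counting spanning trees, forests of a
given size, and nonsingular column subsets of a matrix. A general matroid has
no short description, so an algorithm reaches it through an oracle that
reports the rank of a set, or only whether the set is independent. In this
model a nearly uniform basis of an $n$-element matroid costs about $n$ queries,
and the reduction from counting to sampling asks for about $n/\eps^2$ samples.
For several spin systems, this quadratic cost of counting has recently been
avoided~\cite{AFFGW25,CCLZ26}.

We prove that it cannot be avoided for matroids. Our lower bound is
unconditional and applies to all randomized adaptive algorithms. It holds for
the rank oracle, which is the stronger of the two. The main idea is to plant
many independent defects in the matroid so that their effect on the number of
bases is not a linear function of the rank values. The rest of this
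introduction gives the statements and compares them with earlier work.

\subsection{Main results}
We fix the counting problem and record the upper bound that follows from known
samplers. We then state the matching lower bound, which is the new result.

Let $M$ be a matroid of rank $r$ on a set $E$ of $n$ elements, with rank
function $\rk$, and put $k=\min\{r,n-r\}$. Its Tutte polynomial is
\begin{equation}\label{eq:tutte}
 T_M(x,y)=\sum_{A\subseteq E}(x-1)^{r-\rk A}(y-1)^{|A|-\rk A},
\end{equation}
with $0^0=1$. The values at $(1,1)$, $(2,1)$, and $(1,2)$ count bases,
independent sets, and spanning sets. The line $x=1$ gives reliability. We call
$(x,y)$ \emph{admissible} if
\[
 x,y\ge1\quad\text{and}\quad q:=(x-1)(y-1)<1.
\]
On the boundary curve $q=1$, the value $T_M(x,y)$ depends only on $n$ and $r$,
so no queries are needed.

\begin{definition}[Approximate counting]
An algorithm \emph{$\eps$-approximates} $T_M(x,y)$ if, given $n$, $r$, and an
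oracle for any matroid $M$ with these parameters, it returns a number in
$[(1-\eps)T_M(x,y),(1+\eps)T_M(x,y)]$ with probability at least $2/3$. Its
cost is the maximum over $M$ of its expected number of queries.
\end{definition}

The notation $\Ot$ hides a fixed power of $\log(n/\eps)$, and $\Omegat$ hides
division by a fixed power of $\log(k/\eps)$. Constants may depend on the fixed
point $(x,y)$. The first theorem combines the samplers
of~\cite{ALOVV21,CGZZ23} with simulated annealing.

\begin{theorem}[Upper bound]\label{thm:upper}
Let $0<\eps\le1/2$. The number of bases can be $\eps$-approximated with
$\Ot(k^2/\eps^2)$ rank queries, or with $\Ot((n-r)^2/\eps^2)$ independence
queries. For fixed admissible $(x,y)$, the value $T_M(x,y)$ can be
$\eps$-approximated with $\Ot(n^2/\eps^2)$ rank queries.
\end{theorem}
We include the short derivation in Section~\ref{sec:upper}.

The lower bound matches the dependence on both the size and the accuracy.
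\begin{theorem}[Lower bound]\label{thm:lower}
For every admissible $(x,y)$ there are constants $c,k_0>0$ with the following
property. If $k\ge k_0$ and $2^{-ck}\le\eps\le1/2$, then every randomized
algorithm that $\eps$-approximates $T_M(x,y)$ makes $\Omegat(k^2/\eps^2)$ rank
queries in worst-case expectation.
\end{theorem}
Section~\ref{sec:lower} proves a stronger statement,
Theorem~\ref{thm:explicit}, which also covers very coarse approximations. For
example, with fixed $0<\gamma<1$, an algorithm making $k^{2-\gamma}$ queries
cannot approximate the number of bases within a factor smaller than
$\exp(k^{\gamma/2}/\operatorname{polylog}k)$. Some lower limit on $\eps$ is
necessary, since $2^n$ queries determine the matroid.

Thus counting bases has rank-query complexity $\widetilde\Theta(k^2/\eps^2)$.
A rank query answers an independence query, so in the worst case over $r$ the
complexity is $\widetilde\Theta(n^2/\eps^2)$ for both oracles. The same
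worst-case rank-query complexity holds at every admissible point.

\subsection{Relation to sampling and counting}
We review the algorithms that our bound shows to be nearly optimal, and then
the earlier lower bounds and techniques.

Feder and Mihail proved rapid mixing of the bases-exchange walk for balanced
matroids~\cite{FM92}. Anari, Liu, Oveis Gharan, and Vinzant proved it for all
matroids and obtained the first polynomial-time randomized approximation
scheme for counting bases~\cite{ALOV19}. The mixing time was later reduced to
$O(r\log r)$~\cite{CGM21,ALOVV21}. Chen, Guo, Zhang, and Zou gave nearly
linear samplers for independent sets and for the random cluster model with
$q\le1$~\cite{CGZZ23}. For small rank, Anari and Derezi\'nski count bases with
$(n+\eps^{-2})\operatorname{poly}(r,\log n)$ independence
queries~\cite{AD20}. Theorem~\ref{thm:lower} shows that the factor multiplying
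$\eps^{-2}$ in such a bound must be at least nearly $r^2$.

Earlier lower bounds either restrict the algorithm or ask for far more
accuracy. Azar, Broder, and Frieze showed that \emph{deterministic} algorithms
with polynomially many independence queries cannot approximate the number of
bases within $2^{o(n/\log^2n)}$~\cite{ABF94}. Hiding a single non-basis gives
lower bounds for exact problems~\cite{JK82}, including $\Omega(n^2)$
randomized queries for connectivity~\cite{HFL23}, but changes the count only
by one. Kolmogorov~\cite{Kol18} and Guo, Liu, Yang, Yin, and
Zhang~\cite{GLYYZ26} bound the number of samples needed by an algorithm that
sees only the energies of Gibbs samples. Those bounds say nothing about
algorithms that inspect the instance in other ways. We know of no earlier
superlinear lower bound for randomized counting of bases at constant $\eps$.

For convex bodies, Rademacher and Vempala proved a nearly quadratic membership
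lower bound for volume~\cite{RV08}. Liu, Peng, Stepin, and Tang proved a nearly
cubic bound for isotropic rounding by charging the loss of posterior variance
to the entropy of the answers~\cite{LPST26}. Both arguments use a posterior
that remains a product measure. We also compare variance with entropy, but a
rank query returns a sum and destroys the product structure.

The closest technique is that of Braverman, Garg, and Woodruff for the
streaming coin problem~\cite{BGW20} and of Sawettamalya and Yu for
gap-majority composition in communication complexity~\cite{SY26}. Both measure
progress by the conditional variance of a sum and charge it to information
about single coordinates. Proposition~\ref{prop:variance} follows that plan,
with a self-contained proof in which the hardness of one coordinate comes from
an integer relation. Its simplest case is a query form of the Gap-Hamming
bound of Chakrabarti and Regev~\cite{CR12}.

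Our bound is specific to the oracle model. We do not claim that the hard
matroids are representable, so faster algorithms for explicit graphs or
matrices are not excluded.

Section~\ref{sec:prelim} collects standard facts and
Section~\ref{sec:overview} outlines both arguments. The proofs occupy
Sections~\ref{sec:upper} and~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prelim}
This section lists the facts about matroids, sampling, and information that
the proofs use.

\paragraph{Notation.}
We write $A+e$ and $A-e$ for adding and removing an element. The distance
between two sets is the size of their symmetric difference. For a set $F$, the
function $\one_F$ is defined on \emph{sets}: it equals one at $F$ and zero at
every other set. Logarithms are natural unless a base is shown. The positive
constants $c,C$ depend only on $(x,y)$ and may change from line to line. For a
random variable, $\|X\|_2=(\E X^2)^{1/2}$.

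\paragraph{Matroids.}
See~\cite{Oxl11} for background. An integer-valued function is the rank
function of a matroid exactly when, for all $A$ and distinct $e,f\notin A$,
\begin{equation}\label{eq:axioms}
 \begin{gathered}
 \rk\emptyset=0,\qquad \rk(A+e)-\rk A\in\{0,1\},\\
 \rk(A+e)+\rk(A+f)\ge\rk(A+e+f)+\rk A.
 \end{gathered}
\end{equation}
Under direct sums, ranks add and Tutte polynomials multiply. A coloop
contributes the factor $x$ and a loop the factor $y$. The dual $M^*$ has rank
function $|A|+\rk(E\setminus A)-r$ and satisfies $T_{M^*}(x,y)=T_M(y,x)$. A set
spans $M^*$ exactly when its complement is independent in $M$.

\paragraph{Samplers.}
Give the elements positive weights, and give each basis the product of its
weights. The bases-exchange walk removes a uniform element of the current basis
and completes the remainder to a basis, choosing the new element with
probability proportional to its weight. From any starting basis, it is within
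total variation distance $\gamma$ of the weighted distribution after
$O(r\log(r/\gamma))$ steps~\cite[Theorem~1]{ALOVV21}.

For $0\le q\le1$ and $\zeta>0$, the random cluster measure gives
$A\subseteq E$ probability proportional to $q^{r-\rk A}\zeta^{|A|}$. It can be
sampled within distance $\gamma$ using
$O((1+\zeta^{-1})n\log(n/\gamma)\log n)$ expected rank
queries~\cite[Theorem~4]{CGZZ23}. These two results are used only for the
upper bound.

\paragraph{Information.}
Write $\Ent$ for entropy and $I$ for mutual information. Let
$\tau_1,\ldots,\tau_N$ be independent and uniform on a finite set $\Lambda$,
and let $Y$ be a finite-valued random variable. The chain rule, applied in
either order, gives
\begin{equation}\label{eq:chain}
 \sum_{i=1}^N I(\tau_i;Y,\tau_{<i})\le\Ent(Y)
 \quad\text{and}\quad
 \sum_{i=1}^N I(\tau_i;Y,\tau_{>i})\le\Ent(Y).
\end{equation}
If $\mu$ is the law of $Y$ and $\mu_\theta$ its law given $\tau_i=\theta$,
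then Pinsker's and Jensen's inequalities give
\begin{equation}\label{eq:pinsker}
 \sum_{\theta\in\Lambda}\|\mu_\theta-\mu\|_1\le|\Lambda|\sqrt{2I(\tau_i;Y)}.
\end{equation}

\section{Overview}\label{sec:overview}
We explain where the quadratic cost of annealing comes from, and then why no
other algorithm can do better. Logarithmic factors are ignored in this section.

\subsection{The quadratic counting algorithm}
Fix a basis $B_0$ and weight each basis $B$ by $\lambda^{|B\setminus B_0|}$.
The total weight is one at $\lambda=0$ and is the number of bases at
$\lambda=1$. Raising $\lambda$ by factors of $1+1/r$, with one sample at each
value, gives an estimator of constant relative variance. Averaging
$1/\eps^2$ copies uses $r/\eps^2$ samples. Each sample takes $r$ steps of the
bases-exchange walk, and each step is a binary search. Passing to the dual
replaces $r$ by $n-r$.

\subsection{The counting lower bound}
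The hard matroid is a direct sum of about $k$ blocks. Each block is a uniform
matroid on $m=\Theta(\log(k/\eps))$ elements with $K\approx k/\eps^2$ bases.
In each block we choose about $K$ well-separated bases and plant an independent
random defect near each of them. There are $N\approx k^2/\eps^2$ defects in
total, and each changes the logarithm of the count by about $1/K$. Together
they produce fluctuations of size $\sqrt N/K\approx\eps$. An accurate algorithm
must therefore estimate a sum of $N$ independent terms to well within its
standard deviation.

The simplest defect deletes one basis, but it does not give the bound. A
single rank query can test a random candidate basis in every block at once.
Its answer estimates the sum of the deleted fractions with variance at most
$k$, so $k/\eps^2$ queries estimate the leading term of the logarithm of the
count.

We therefore also use a defect that lowers the rank of one basis by two. Such
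a set is counted twice by the rank function but only once as a non-basis. Its
neighbors lose rank as well, and we cancel their contribution with other
defects. The result is two equally long lists of defects whose rank functions
have the same sum \emph{on every set}, while their total numbers of deleted
bases differ by one (Lemma~\ref{lem:relation}). Every rank query obeys the
relation between the two lists, and the count does not.

To handle adaptivity, fix the answers and reveal the defects one at a time.
The answers form a system of linear equations, so the past affects the future
only through a vector of partial sums. Each martingale increment of the target
sum is then the contribution of one defect plus a difference of two potentials.
The relation between the lists produces a closed cycle of possible steps,
around which the potentials cancel and the contributions do not. Hence some
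increment on the cycle is large. If the answers have small entropy, the steps
of a typical cycle have comparable probabilities, and the variance survives
(Proposition~\ref{prop:variance}). A rank answer has only $O(\log k)$ bits, so
about $N$ queries are required.

\section{A Quadratic Algorithm for Counting}\label{sec:upper}
We prove Theorem~\ref{thm:upper} by a standard annealing
argument~\cite{SVV09,Kol18}. We first bound the number of samples and then the
number of queries per sample.

The following form of annealing bounds the variance of the whole telescoping
product at once, as in~\cite{FGYZ21,GLYYZ26}.
\begin{lemma}[Annealing]\label{lem:anneal}
Let $Z(\lambda)=\sum_\sigma c_\sigma\lambda^{H(\sigma)}$ be a finite sum with
$c_\sigma\ge0$ and $H(\sigma)\in\{0,\ldots,d\}$, where $d\ge1$. Put
$\mu_\lambda(\sigma)=c_\sigma\lambda^{H(\sigma)}/Z(\lambda)$. Suppose $Z(0)>0$
and $D\ge1$ are known and $Z(\lambda)\le Z(0)e^{D\lambda}$ for $\lambda>0$.
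For $0<\eps\le1/2$, one can estimate $Z(1)$ to relative error $\eps$, with
probability at least $2/3$, from $s=O(d\eps^{-2}\log(D/\eps))$ independent
samples. Each sample need only be within total variation distance $1/(10s)$ of
$\mu_\lambda$ for a prescribed $\lambda\in(0,1]$.
\end{lemma}
\begin{proof}
Put $g=1+1/d$, $J=\lceil\log_g(8D/\eps)\rceil$, and $\lambda_j=g^{j-J}$. Draw
independent $\sigma_j\sim\mu_{\lambda_j}$ for $0\le j<J$, and set
$Y=\prod_jg^{H(\sigma_j)}$. Then $\E Y=Z(1)/Z(\lambda_0)$ and
\[
 \frac{\E Y^2}{(\E Y)^2}
 =\prod_{j=0}^{J-1}\frac{Z(\lambda_{j+2})Z(\lambda_j)}{Z(\lambda_{j+1})^2}
 =\frac{Z(g)}{Z(1)}\cdot\frac{Z(\lambda_0)}{Z(\lambda_1)}\le g^d\le e.
\]
By Chebyshev's inequality, the average $\overline Y$ of
$\lceil200/\eps^2\rceil$ copies has relative error at most $\eps/4$ except with
probability $1/7$. Since $1\le Z(\lambda_0)/Z(0)\le e^{\eps/8}$, the output
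$Z(0)\overline Y$ is then accurate. Approximate samples add at most $1/10$ to
the failure probability.
\end{proof}

The walk can be run using only tests of whether a set is spanning.
\begin{lemma}[Spanning tests]\label{lem:span}
In a matroid with $1\le r<n$, a basis can be found with $O(r\log n)$ spanning
tests, and a step of the weighted bases-exchange walk takes $O(\log n)$ tests.
\end{lemma}
\begin{proof}
Order the elements and start with $B=\emptyset$. By binary search, find the
shortest prefix whose union with $B$ spans. Stop if the prefix is empty, and
otherwise add its last element to $B$ and repeat. The prefixes strictly shrink,
so the final set is a minimal spanning set. This takes $r+1$ searches.

For a step from $B$ that removes $e$, order the elements outside $B-e$ by
independent exponential variables whose rates are their weights. Find the
shortest prefix whose union with $B-e$ spans. Its last element is the first one
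that completes $B-e$ to a basis, and so has the required law.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
If $k=0$ there is exactly one basis. Otherwise find a basis $B_0$ and put
$Z(\lambda)=\sum_B\lambda^{|B\setminus B_0|}$, summing over bases. Then $Z(0)=1$
and $Z(\lambda)\le\sum_j\binom rj\binom{n-r}j\lambda^j\le e^{n^2\lambda}$.
Lemma~\ref{lem:anneal} applies with $d=r$ and $D=n^2$. By Lemma~\ref{lem:span}
and the mixing bound, each sample costs $\Ot(r)$ spanning tests, for a total of
$\Ot(r^2/\eps^2)$. Applied to $M^*$, the same algorithm makes
$\Ot((n-r)^2/\eps^2)$ independence queries to $M$. With a rank oracle we use
the cheaper of the two.

For an admissible point with $y>1$, put
\[
 Z(\lambda)=\sum_{A\subseteq E}q^{r-\rk A}(y-1)^{|A|-r}\lambda^{n-|A|}.
\]
Then $Z(1)=T_M(x,y)$, $Z(0)=(y-1)^{n-r}$, and
$Z(\lambda)\le Z(0)e^{n\lambda/(y-1)}$. The law $\mu_\lambda$ is the random
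cluster measure with $\zeta=(y-1)/\lambda\ge y-1$. Lemma~\ref{lem:anneal} with
$d=n$ therefore gives $\Ot(n^2/\eps^2)$ rank queries. The case $y=1<x$ follows
by duality.
\end{proof}

\section{A Quadratic Lower Bound for Counting}\label{sec:lower}
We construct a random matroid and show that the logarithm of its Tutte
polynomial is close to a sum of independent terms. We then bound the variance
that this sum retains after an adaptive transcript, and choose the block size
in Section~\ref{sec:finish}. An admissible point $(x,y)$ is fixed throughout.

We prove the following version of Theorem~\ref{thm:lower}, stated for additive
error in the logarithm.
\begin{theorem}[Explicit lower bound]\label{thm:explicit}
There are constants $c,k_0>0$ such that the following holds whenever $k\ge k_0$
and $2^{-ck}\le\eta\le c\sqrt k$. Suppose a randomized algorithm estimates
$\log T_M(x,y)$ within additive error $\eta$, with probability at least $2/3$,
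for every matroid of rank $r$ on $n$ elements. Then its worst-case expected
number of rank queries is at least
\[
 \frac{c\,k^2}{\eta^2\log^{24}(k/\eta)}.
\]
This remains true if $M$ is promised to be a direct sum of matroids with
$O(\log(k/\eta))$ elements each.
\end{theorem}
For $\eps\le1/2$, relative error $\eps$ implies additive error at most $2\eps$
in the logarithm. Taking $\eta=2\eps$ gives Theorem~\ref{thm:lower}.

\subsection{Local defects in a uniform matroid}\label{sec:family}
We define the defects, prove the relation between them, and assemble the hard
matroid. Packing separated defects into a uniform matroid goes back to the
counting of paving matroids~\cite{Knu74}. Our blocks are examples of the
elementary split matroids of~\cite{BKSYY23}, and we verify the rank axioms
directly.

Since $q<1$, we can fix positive integers $a,a'$ with
\begin{equation}\label{eq:slope}
 (x-1)a/a'<1\quad\text{and}\quad(y-1)a'/a<1.
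\end{equation}
For counting bases, $a=a'=1$ will do. For an integer $t\ge3$, to be chosen
later, set
\[
 h=at,\qquad h'=a't,\qquad m=h+h',\qquad K=\binom mh\ge2^t.
\]
Let $W$ be a set of $m$ elements. For $G\subseteq W$ and an integer $\rho\ge0$,
the function $\min\{|A|,h,|A\setminus G|+\rho\}$ is a matroid rank function.
Indeed, it is the truncation at $h$ of the direct sum of a uniform matroid on
$G$ and the free matroid on $W\setminus G$. We write it as
$\min\{|A|,h\}-\delta_{G,\rho}(A)$, where
\[
 \delta_{G,\rho}(A)=
 \begin{cases}
  \max\{0,\,|A\cap G|-\rho\},&|A|\le h,\\
  \max\{0,\,h-\rho-|A\setminus G|\},&|A|>h.
 \end{cases}
\]
We call $\delta_{G,\rho}$ a \emph{defect}.

Fix a \emph{center} $F\subseteq W$ with $|F|=h$. Below, $e$ ranges over $F$ and
$f$ over $W\setminus F$. The formula above gives
\begin{align}
 \delta_{F',h-1}&=\one_{F'}\qquad\text{whenever }|F'|=h,\label{eq:d1}\\
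 \delta_{F-e,h-2}&=\one_F+\one_{F-e}+\sum_f\one_{F-e+f},\label{eq:d2}\\
 \delta_{F+f,h-1}&=\one_F+\one_{F+f}+\sum_e\one_{F-e+f},\label{eq:d3}\\
 \delta_{F,h-2}&=2\cdot\one_F+\sum_e\one_{F-e}+\sum_f\one_{F+f}
                 +\sum_{e,f}\one_{F-e+f}.\label{eq:d4}
\end{align}
Put $\ell=hh'+m-1\le m^2$, and form two lists of $\ell$ functions each.
\begin{itemize}
\item The first list contains $\delta_{F,h-2}$ once, $\delta_{F,h-1}$ repeated
$m-2$ times, and $\delta_{F-e+f,h-1}$ for every pair $(e,f)$.
\item The second list contains $\delta_{F-e,h-2}$ for every $e$,
$\delta_{F+f,h-1}$ for every $f$, and the zero function repeated $hh'-1$ times.
\end{itemize}
Label the positions of the first list $\alpha_1,\ldots,\alpha_\ell$ and those
of the second $\beta_1,\ldots,\beta_\ell$. These form a set $\Lambda$ of $2\ell$
distinct labels, even though some functions are repeated. Write
$\delta^F_\theta$ for the function with label $\theta$. For any other center we
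transport the lists by a fixed permutation of $W$, so the same labels serve for
all centers. Each $\delta^F_\theta$ is supported on the
$1+m+hh'\le m^2$ sets in \eqref{eq:d4}, all within distance two of $F$.

Call a function $\phi:\Lambda\to\R^Q$ \emph{balanced} if
$\sum_{s=1}^\ell\phi(\alpha_s)=\sum_{s=1}^\ell\phi(\beta_s)$. The weight of a set
in the Tutte polynomial of the uniform matroid, and the weight removed by a
defect, are
\[
 \omega(A)=\begin{cases}(x-1)^{h-|A|},&|A|\le h,\\(y-1)^{|A|-h},&|A|>h,\end{cases}
 \qquad
 w(\theta)=\sum_{A\subseteq W}\omega(A)\bigl(1-q^{\delta^F_\theta(A)}\bigr).
\]
By symmetry, $w$ does not depend on $F$. At $(1,1)$, it is the number of bases
that the defect destroys.

The next lemma separates what the oracle sees from what must be counted.
\begin{lemma}[A relation between defects]\label{lem:relation}
For every $A\subseteq W$, the function $\theta\mapsto\delta^F_\theta(A)$ is
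balanced. In contrast,
\[
 \Delta:=\sum_{s=1}^\ell w(\alpha_s)-\sum_{s=1}^\ell w(\beta_s)=-(1-q)^2\ne0.
\]
Moreover, $0\le w(\theta)\le Cm^2$ for every label.
\end{lemma}
\begin{proof}
By \eqref{eq:d1}--\eqref{eq:d4}, each of the two lists sums to
\[
 m\cdot\one_F+\sum_e\one_{F-e}+\sum_f\one_{F+f}+2\sum_{e,f}\one_{F-e+f}.
\]
This proves the first assertion. For $d\in\{0,1\}$ we have $1-q^d=(1-q)d$,
whereas $1-q^2=2(1-q)-(1-q)^2$. The terms linear in the defects cancel in
$\Delta$ by the first assertion. The value two occurs only once in the two
lists, namely for $\delta_{F,h-2}$ at $A=F$, where $\omega(F)=1$. This gives the
value of $\Delta$. Finally, a defect is supported on at most $m^2$ sets, each of
size $h-1$, $h$, or $h+1$, and hence of weight at most $\max\{x,y\}$.
\end{proof}

At most $\sum_{s\le3}\binom hs\binom{h'}s\le(1+hh')^3\le m^6$ sets of size $h$
lie within distance six of a given one. A greedy choice therefore gives
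\[
 L=\lfloor K/m^6\rfloor
\]
centers $F_1,\ldots,F_L$ at pairwise distance at least eight. We fix these
centers. Defects placed at different centers do not interact.

\begin{lemma}[Blocks]\label{lem:block}
For any labels $\theta_1,\ldots,\theta_L$, the function
\[
 A\longmapsto\min\{|A|,h\}-\sum_{j=1}^L\delta^{F_j}_{\theta_j}(A)
\]
is the rank function of a matroid of rank $h$ on $W$. Its Tutte polynomial at
$(x,y)$ is $U-\sum_jw(\theta_j)$, where $U=\sum_A\omega(A)$ satisfies
$K\le U\le CK$.
\end{lemma}
\begin{proof}
The supports of defects at different centers are at distance at least four.
Each condition in \eqref{eq:axioms} involves sets at mutual distance at most
two, and so meets the support of at most one defect. The condition holds for a
single defect, and hence it holds here. All defects vanish at $W$ because
$h'\ge3$, so the rank is $h$.

If the total defect at $A$ is $d$, the term of $A$ in \eqref{eq:tutte} is
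$\omega(A)q^d$. Since the supports are disjoint, summing over $A$ gives the
formula. The sets of size $h$ contribute $K$ to $U$. For the upper bound, use
$\binom m{h-s}\le K(a/a')^s$ and $\binom m{h+s}\le K(a'/a)^s$. By
\eqref{eq:slope}, $U/K$ is at most the sum of two convergent geometric series.
\end{proof}

Assume $m\le k$, and put $p=\lfloor k/m\rfloor$ and $N=pL$. Choose
$\tau=(\tau_1,\ldots,\tau_N)$ uniformly from $\Lambda^N$. Split it into $p$
groups of $L$ labels, and let $M_1,\ldots,M_p$ be the corresponding blocks, on
disjoint copies of $W$. Since $ph\le r$ and $ph'\le n-r$, we can define
\begin{equation}\label{eq:family}
 M=M_1\oplus\cdots\oplus M_p\oplus(r-ph\text{ coloops})
   \oplus(n-r-ph'\text{ loops}).
\end{equation}
This matroid has $n$ elements and rank $r$. Only $\tau$ is hidden from the
algorithm.

\subsection{Estimates for the Tutte polynomial}
We compare $\log T_M(x,y)$ with the sum
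\[
 S=\sum_{j=1}^Nw(\tau_j).
\]
The quadratic term in the expansion of the logarithm need not have small mean.
Its fluctuations are small, and that is all we need.

\begin{lemma}[Linearization]\label{lem:linear}
Suppose $t$ exceeds a sufficiently large constant. Then $\log T_M(x,y)$ lies in
an interval of length at most $k$ that does not depend on $\tau$. Moreover,
\[
 \log T_M(x,y)=X_0-S/\overline U+R,
\]
where $X_0$ and $\overline U$ are deterministic, $3K/4\le\overline U\le CK$, and
$\|R\|_2\le Cm^4\sqrt p\,L/K^2$.
\end{lemma}
\begin{proof}
Write $T_b=T_{M_b}(x,y)$ and $\overline U=\E T_b$. We have
$L\max w\le CK/m^4\le U/4$ for large $t$, so $3U/4\le T_b\le U$. Up to the known
contribution of loops and coloops, $\log T_M(x,y)$ equals $\sum_b\log T_b$. It
therefore ranges over an interval of length at most $p\log(4/3)\le k$.

Put $\xi_b=1-T_b/\overline U$. Then $|\xi_b|\le1/3$, and
\[
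 \log T_b=\log\overline U-\xi_b+R_b\quad\text{with}\quad|R_b|\le\xi_b^2.
\]
By Lemma~\ref{lem:block}, $\overline U\xi_b$ is the sum of $w(\tau_j)-\E w(\tau_j)$
over the $L$ labels of block $b$. These terms are independent, centered, and
bounded by $Cm^2$. Hence $\E R_b^2\le\E\xi_b^4\le CL^2m^8/K^4$. Also
$\sum_b\xi_b=(S-\E S)/\overline U$. Take $R=\sum_b(R_b-\E R_b)$ and use the
independence of the blocks.
\end{proof}

\subsection{Variance after an adaptive transcript}
This subsection uses only the set of labels and the notion of a balanced
function. A \emph{balanced query} is a list of balanced functions
$\phi_1,\ldots,\phi_N:\Lambda\to\R$, and its answer is $\sum_j\phi_j(\tau_j)$.
Constant functions are balanced. By Lemmas~\ref{lem:relation}
and~\ref{lem:block}, every rank query to the matroid \eqref{eq:family} is
therefore a balanced query.

The following estimate says that such queries leave most of an unbalanced sum
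undetermined, unless their answers carry a great deal of information.
\begin{proposition}[Posterior variance]\label{prop:variance}
Let $\tau$ be uniform on $\Lambda^N$, and let $\Pi\in\R^Q$ be the list of answers
received by a deterministic adaptive algorithm making $Q$ balanced queries. For
any $w:\Lambda\to\R$, put $S=\sum_jw(\tau_j)$ and
$\Delta=\sum_sw(\alpha_s)-\sum_sw(\beta_s)$. Then
\[
 \E\Var(S\mid\Pi)\ge
 \frac{\Delta^2}{4\ell^2}\Bigl(N-4\ell\sqrt{2N\Ent(\Pi)}\Bigr).
\]
In particular, $\E\Var(S\mid\Pi)\ge\Delta^2N/(8\ell^2)$ if
$\Ent(\Pi)\le N/(128\ell^2)$.
\end{proposition}
\begin{proof}
\emph{Martingale increments.}
An attainable transcript $\pi$ determines all $Q$ queries asked along it.
Collect their $j$th functions into a balanced function
$\Phi^\pi_j:\Lambda\to\R^Q$. Induction over the queries shows that
\[
 \Pi=\pi\quad\Longleftrightarrow\quad\sum_{j=1}^N\Phi^\pi_j(\tau_j)=\pi.
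\]
Define the partial sums $V_i=\sum_{j\le i}\Phi^\Pi_j(\tau_j)$. Given $\Pi=\pi$ and
$\tau_{\le i}$, the remaining labels are uniform on the solutions of
$\sum_{j>i}\Phi^\pi_j(\tau_j)=\pi-V_i$. Hence there is a function $G_i$ with
\[
 \E\Bigl[\sum_{j>i}w(\tau_j)\Bigm|\Pi,\tau_{\le i}\Bigr]=G_i(\Pi,V_i).
\]
Set $G_i=0$ at pairs that do not occur. The martingale
$\E[S\mid\Pi,\tau_{\le i}]$ runs from $\E[S\mid\Pi]$ to $S$. Orthogonality of its
increments gives
\begin{equation}\label{eq:increments}
 \E\Var(S\mid\Pi)=\sum_{i=1}^N\E D_i^2,\qquad
 D_i=w(\tau_i)+G_i(\Pi,V_i)-G_{i-1}(\Pi,V_{i-1}).
\end{equation}

\emph{Information at the two ends of a step.}
Put $I_i=I(\tau_i;\Pi,V_{i-1})$ and $I_i'=I(\tau_i;\Pi,V_i)$. The vector $V_{i-1}$
is a function of $(\Pi,\tau_{<i})$. The vector
$V_i=\Pi-\sum_{j>i}\Phi^\Pi_j(\tau_j)$ is a function of $(\Pi,\tau_{>i})$. Data
processing and \eqref{eq:chain} therefore give
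\begin{equation}\label{eq:info}
 \sum_iI_i\le\Ent(\Pi)\quad\text{and}\quad\sum_iI_i'\le\Ent(\Pi).
\end{equation}
Fix $i$ and abbreviate $\Phi^\pi=\Phi^\pi_i$. Let $\mu$ and $\mu'$ be the laws of
$(\Pi,V_{i-1})$ and $(\Pi,V_i)$, and let $\mu_\theta$ and $\mu'_\theta$ be their
laws given $\tau_i=\theta$. We view them as finitely supported functions of an
attainable transcript $\pi$ and a point $v\in\R^Q$. They satisfy
\begin{equation}\label{eq:shift}
 \mu_\theta(\pi,v)=\mu'_\theta\bigl(\pi,v+\Phi^\pi(\theta)\bigr).
\end{equation}

\emph{A closed cycle of steps.}
For $0\le s\le\ell$ put
$o^\pi_s=\sum_{u\le s}\bigl(\Phi^\pi(\alpha_u)-\Phi^\pi(\beta_u)\bigr)$. Since
$\Phi^\pi$ is balanced, $o^\pi_0=o^\pi_\ell=0$. To each pair $(\pi,v)$ we attach
$2\ell$ steps. Step $u$ has a label $\theta_u$ and a start $v_u$, given by
\[
 (\theta_{2s-1},v_{2s-1})=(\alpha_s,\,v+o^\pi_{s-1}),\qquad
 (\theta_{2s},v_{2s})=(\beta_s,\,v+o^\pi_s)\qquad(1\le s\le\ell),
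\]
and it ends at $v_u'=v_u+\Phi^\pi(\theta_u)$. Steps $2s-1$ and $2s$ have the same
end. Steps $2s$ and $2s+1$ have the same start, and so do steps $2\ell$ and $1$.
Define the mass and the increment of step $u$ by
\[
 f_u(\pi,v)=\mu_{\theta_u}(\pi,v_u),\qquad
 d_u(\pi,v)=w(\theta_u)+G_i(\pi,v_u')-G_{i-1}(\pi,v_u).
\]
In the alternating sum of the increments, all values of $G_i$ and $G_{i-1}$
cancel. Thus $\sum_u(-1)^{u-1}d_u=\Delta$ at every $(\pi,v)$, and
Cauchy--Schwarz gives $\sum_ud_u^2\ge\Delta^2/(2\ell)$.

Each label occurs in exactly one step, and for fixed $\pi$ the map
$v\mapsto v_u$ is a translation. Each $f_u$ is therefore a probability mass
function, and
\begin{equation}\label{eq:cycle}
 \E D_i^2=\frac1{2\ell}\sum_{\pi,v}\sum_{u=1}^{2\ell}f_u(\pi,v)\,d_u(\pi,v)^2
 \ge\frac{\Delta^2}{4\ell^2}\sum_{\pi,v}\min_uf_u(\pi,v).
\end{equation}

\emph{Overlap of the masses.}
Consecutive steps share an end or a start. Using \eqref{eq:shift} in the first
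case, we obtain
\[
 \|f_{2s-1}-f_{2s}\|_1=\|\mu'_{\alpha_s}-\mu'_{\beta_s}\|_1,\qquad
 \|f_{2s}-f_{2s+1}\|_1=\|\mu_{\beta_s}-\mu_{\alpha_{s+1}}\|_1.
\]
Apply the triangle inequality through $\mu'$ and $\mu$, respectively. Each label
is used at most once for each of the two laws, so \eqref{eq:pinsker} yields
\[
 \sum_{u=1}^{2\ell-1}\|f_u-f_{u+1}\|_1
 \le2\ell\Bigl(\sqrt{2I_i}+\sqrt{2I_i'}\Bigr).
\]
Pointwise, $\min_uf_u\ge f_1-\sum_{u<2\ell}|f_u-f_{u+1}|$. Hence
\eqref{eq:cycle} gives
\[
 \E D_i^2\ge\frac{\Delta^2}{4\ell^2}
 \Bigl(1-2\ell\sqrt{2I_i}-2\ell\sqrt{2I_i'}\Bigr).
\]
By \eqref{eq:info} and Cauchy--Schwarz, each of $\sum_i\sqrt{2I_i}$ and
$\sum_i\sqrt{2I_i'}$ is at most $\sqrt{2N\Ent(\Pi)}$. Summing over $i$ in
\eqref{eq:increments} proves the proposition.
\end{proof}

\subsection{From variance to query complexity}\label{sec:finish}
We transfer the variance bound to the Tutte polynomial and then choose $t$ so
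that the remaining uncertainty exceeds the permitted error.

The first step combines the two preceding subsections.
\begin{lemma}[Error from a short transcript]\label{lem:error}
There are constants $t_0$ and $0<c_1\le1$ with the following property. Suppose
$t\ge t_0$ and $m\le k$. Let $\Pi$ be the transcript of a deterministic
algorithm making balanced queries, with $\Ent(\Pi)\le N/(128\ell^2)$. Then every
function $g$ satisfies
\[
 \E\bigl(g(\Pi)-\log T_M(x,y)\bigr)^2\ge\frac{c_1k}{m^{11}K}.
\]
\end{lemma}
\begin{proof}
The conditional mean minimizes squared error. Thus Lemma~\ref{lem:linear}, the
triangle inequality, and Proposition~\ref{prop:variance} give
\[
 \|g(\Pi)-\log T_M(x,y)\|_2
 \ge\frac{\sqrt{\E\Var(S\mid\Pi)}}{\overline U}-\|R\|_2
 \ge\frac{c\sqrt{pL}}{m^2K}-\frac{Cm^4\sqrt p\,L}{K^2}.
\]
Here we used $|\Delta|=(1-q)^2$ and $\ell\le m^2$. The ratio of the second term
to the first is at most $Cm^6\sqrt L/K\le Cm^3/\sqrt K$. Since $K\ge2^t$ and
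$m=(a+a')t$, this ratio is at most $1/2$ for large $t$. For large $t$ we also
have
\begin{equation}\label{eq:sizes}
 p\ge\frac k{2m}\quad\text{and}\quad L\ge\frac K{2m^6}.
\end{equation}
The squared error is therefore at least $cpL/(m^4K^2)\ge c_1k/(m^{11}K)$.
\end{proof}

It remains to turn a constant success probability into a small mean squared
error, and to count the bits in the transcript.
\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
\emph{Choice of the block size.}
Let $t$ be the largest integer for which
\begin{equation}\label{eq:choice}
 m^{11}K\le\frac{c_1k}{3\eta^2}.
\end{equation}
If the constant $c$ in the theorem is small enough, the assumption
$\eta\le c\sqrt k$ ensures that such an integer exists and that $t\ge t_0$.
Since $K\ge2^t$, we have
\[
 m\le(a+a')\log_2(k/\eta^2)\le C\log(k/\eta).
\]
For small $c$ and large $k$, the assumption $\eta\ge2^{-ck}$ then gives $m\le k$.
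So the family \eqref{eq:family} is defined and satisfies the promise in the
theorem. Increasing $t$ by one multiplies $m^{11}$ by at most $2^{11}$ and $K$
by at most $(2a+2a')^{a+a'}$. Maximality of $t$ therefore gives
$m^{11}K\ge ck/\eta^2$. With \eqref{eq:sizes}, this yields
\begin{equation}\label{eq:threshold}
 \frac N{\ell^2}\ge\frac{kK}{4m^{11}}\ge\frac{ck^2}{\eta^2m^{22}}.
\end{equation}

\emph{Amplification.}
Let $Q$ be the worst-case expected cost of the algorithm, which we may assume
is finite. Stop a run, with an arbitrary output, if it is about to exceed $12Q$
queries. By Markov's inequality, the stopped algorithm succeeds with
probability at least $7/12$ on each matroid of the family. The median of
$O(\log(k/\eta))$ independent runs fails with probability at most $\eta^2/k^2$,
by Hoeffding's inequality. Move this median to the nearest point of the
interval in Lemma~\ref{lem:linear}. The resulting error is at most $\eta$ on
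success and at most $k$ always, so its mean square is at most $2\eta^2$.

Average over $\tau$ and fix the random bits. We obtain a deterministic
algorithm whose mean squared error under \eqref{eq:family} is at most
$2\eta^2$. After padding with queries to the empty set, it makes exactly
$Q'\le CQ\log(k/\eta)$ queries.

\emph{Entropy of the answers.}
By Lemma~\ref{lem:error} and \eqref{eq:choice}, a transcript of entropy at most
$N/(128\ell^2)$ would leave mean squared error at least $3\eta^2$. Hence
$\Ent(\Pi)>N/(128\ell^2)$. On the other hand, the answer to a given query is a
known integer minus the total defect, which lies in $\{0,\ldots,2p\}$. Since
$2p\le k$, we have $\Ent(\Pi)\le Q'\log(k+1)$. The assumption $\eta\le c\sqrt k$
gives $\log(k+1)\le C\log(k/\eta)$. Combining these bounds with
\eqref{eq:threshold}, we conclude that
\[
 Q\ge\frac{ck^2}{\eta^2m^{22}\log^2(k/\eta)}
  \ge\frac{ck^2}{\eta^2\log^{24}(k/\eta)}.\qedhere
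\]
\end{proof}

The proof uses only that the queries are balanced and that their answers are
short. It therefore also covers an oracle that averages the rank exactly over a
product distribution.
\begin{corollary}[Exact expected ranks]
Fix an integer $s\ge1$. Suppose a query specifies a probability $\rho_e$ for
each element, each a multiple of $2^{-s}$, and receives the exact expected rank
of the random set containing each $e$ independently with probability $\rho_e$.
Then Theorem~\ref{thm:explicit} holds for this oracle, with the bound divided
by $s$.
\end{corollary}
\begin{proof}
An average of balanced queries is balanced. Each block has $m$ elements, so the
expected total defect is a multiple of $2^{-sm}$ in $[0,2p]$. Each answer thus
adds at most $\log(2^{sm}k+1)\le Cs\log(k/\eta)$ to the entropy of the
transcript. The rest of the proof is unchanged.
\end{proof}

\end{document}
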